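\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,mathptmx}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Gm}{{\mathbb G}_{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\pia}{\pi^{\A^1}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathbf{K}^{\mathrm{M}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nrd}{Nrd}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
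\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{subsection}

\begin{document}

\title{{\bf Suslin's cancellation conjecture for Azumaya algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Lambda$ be an Azumaya algebra on an affine $d$-fold over an algebraically closed field. We show that projective $\Lambda$-modules of reduced rank at least $d-1$ are cancellative, except possibly when the reduced rank equals the index of $\Lambda$. The singularities and the characteristic are arbitrary. The exception cannot be removed, and the statement becomes false for general orders.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field, let $X=\Spec A$ be a connected affine $k$-scheme of finite type and of dimension $d$, and let $\Lambda$ be an Azumaya $A$-algebra of degree $e$. All modules will be finitely generated right modules. Locally for the \'etale topology, Morita equivalence turns a projective $\Lambda$-module $P$ into a vector bundle. The rank $\mathrm{rk}_A(P)/e$ of this bundle is the \emph{reduced rank} of $P$, and the greatest common divisor of all reduced ranks is the \emph{index} $\ind(\Lambda)$. Writing $\mathcal V_n(\Lambda)$ for the set of isomorphism classes of projective modules of reduced rank $n$, we have a stabilization map
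\[
s_n:\mathcal V_n(\Lambda)\to \mathrm K_0(\Lambda).
\]
It is injective exactly when all these modules are cancellative, i.e.\ when $P\oplus Q\simeq P'\oplus Q$ with $Q$ projective forces $P\simeq P'$.

Bass' cancellation theorem \cite[Chapter IV]{Bass} was proved from the outset for noncommutative algebras. It applies to modules which locally have a free summand of rank $d+1$, hence for $n\geq (d+1)e$. The improvements that exploit the base field have concerned the case $\Lambda=A$. Suslin showed that $s_d$ is injective \cite{SusCanc}, and Mohan Kumar that $s_{d-2}$ need not be \cite{MK}. The injectivity of $s_{d-1}$ became known as Suslin's cancellation conjecture. Fasel, Rao and Swan treated stably free modules when $(d-1)!\in k^\times$ and $X$ is smooth, or normal with $d\geq 4$ \cite{FRS}. Asok and Fasel treated smooth threefolds in characteristic not $2$ \cite{AF}. Building on work of Du \cite{Du}, Fasel then proved the conjecture for all smooth $X$ with $d!\in k^\times$ \cite{Fasel}. We show that the bound $d-1$ is valid for every Brauer class, whatever the degree, and without either of these two hypotheses.

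\begin{thmintro}\label{thm:main}
Let $X$ be a connected affine scheme of finite type and of dimension $d$ over an algebraically closed field, and let $\Lambda$ be an Azumaya algebra on $X$. Then $s_n:\mathcal V_n(\Lambda)\to \mathrm K_0(\Lambda)$ is injective for
\[
n\geq \max\{d-1,\ 2\ind(\Lambda)\}.
\]
\end{thmintro}

Reduced ranks are multiples of the index, so the second bound only excludes $n=\ind(\Lambda)$. If $X$ is smooth, the index is that of the generic fiber of $\Lambda$, because $\mathrm K_0(\Lambda)$ surjects onto $\mathrm K_0$ of that fiber. The excluded modules are then those whose endomorphism ring is generically a division algebra. The theorem implies for instance that a stably free $\Lambda$-module of rank $r\geq 2$ is free as soon as $re\geq d-1$, where Bass' theorem asks for $r\geq d+1$. For $\Lambda=A$ the index is $1$, and since line bundles are cancellative we obtain Suslin's conjecture itself.

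Neither bound can be lowered in general. For $d-1$ this is Mohan Kumar's theorem, and in reduced rank $\ind(\Lambda)$ cancellation already fails on $\Gm^2$, for algebras of arbitrarily large index (Proposition \ref{prop:torus}). One might hope for a version valid, like Bass' theorem, for all algebras which are finite over $A$. We show that there is none: for each $d\geq 3$, some order over a polynomial ring in $d$ complex variables has a stably free module of rank $d-1$ which is not free (Proposition \ref{prop:order}).

The idea of the proof is to confine the problem to a subscheme on which $\Lambda$ splits. A stable isomorphism is a section of a twisted Stiefel variety. In general position, this section is homotopic to the trivial one outside a curve, on which $\Lambda$ splits by Tsen's theorem. Using a reduced norm and the affineness of $X$, we enlarge the curve to a threefold on which $\Lambda$ still splits. Motivic obstruction theory with supports in this threefold no longer sees the Brauer class. To deal with singularities we work on a \emph{model} of $X$, by which we mean the henselization along $X$ of a smooth affine scheme containing $X$ as a closed subscheme. A model may have large Krull dimension, and the obstructions are controlled by the following result (see Section \ref{sec:twists} for the notation).

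\begin{thmintro}\label{thm:vanishing}
Let $T$ be a model of an affine scheme of finite type and of dimension at most $3$ over an algebraically closed field. Let $\bM$ be a strictly $\A^1$-invariant sheaf with an action of $\Gm^r$, and let $L$ be a $\Gm^r$-torsor on $T$.
\begin{enumerate}
\item $\HH^i(T,\bM(L))=0$ for $i\geq 4$.
\item $\HH^3(T,\bM(L))=0$ if $\bM_{-3}$ is torsion.
\item $\HH^2(T,\bM(L))=0$ if $\bM$ is a quotient of $\KMW_3/N$ for some $N\geq 1$, with $t\in\Gm^r$ acting by $\langle\chi(t)\rangle$ for some character $\chi$.
\end{enumerate}
\end{thmintro}

Section \ref{sec:preliminaries} collects what we need about models, twisted coefficients, Stiefel varieties and representability. In Section \ref{sec:cancellation} we deduce Theorem \ref{thm:main} from Theorem \ref{thm:vanishing} and give the two counterexamples. Theorem \ref{thm:vanishing} is proved in Section \ref{sec:vanishing}.

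\subsubsection*{Related works}

The closest earlier result is \cite{Fasel}. From it we take the plan of analyzing two obstruction groups, and of playing the torsion provided by Suslin matrices against divisibility. Cutting down to a threefold is an idea of \cite{FRS}. Replacing a singular algebra by a henselian ind-smooth one is familiar from left Kan extension arguments in $K$-theory and motivic cohomology, see e.g.\ \cite{EM}. Other borrowed ideas are credited where they are used. Recent work on the commutative problem includes \cite{BFL} for smooth real varieties and \cite{FY} for normal surfaces and threefolds. That cancellation can fail over Azumaya algebras for specifically noncommutative reasons goes back to Ojanguren and Sridharan \cite{OS}.

\section{Preliminaries}\label{sec:preliminaries}

The field $k$ is algebraically closed throughout. Unless otherwise indicated, sheaves and cohomology refer to the Nisnevich topology.

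\subsection{Models}\label{sec:models}

Let $X$ be a closed subscheme of a smooth affine equidimensional $k$-scheme $W$. A \emph{neighborhood} of $X$ is an affine \'etale morphism $W'\to W$ which is an isomorphism over $X$. The limit $Y$ of all neighborhoods is the \emph{model} of $X$ defined by $W$. It is a regular Noetherian affine scheme of finite dimension, and it only depends on the closed subset $X\subset W$. Presheaves on smooth schemes are evaluated on $Y$, and on similar limits, by taking colimits. We use the following properties of a henselian pair $(Y,X)$.

\begin{enumerate}
\item[(H1)] Every nonempty closed subset of $Y$ meets $X$. The scheme $Y$ is henselian along any closed subscheme containing $X$, and a finite $Y$-scheme is henselian along the preimage of $X$.
\item[(H2)] Idempotents in a finite, possibly noncommutative, $\OO(Y)$-algebra lift from $X$ to $Y$. Hence so do projective modules over such an algebra.
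\item[(H3)] A section over $X$ of a smooth affine $Y$-scheme extends to $Y$ \cite{Elkik}.
\item[(H4)] For a bounded below complex $\mathcal K$ of torsion \'etale sheaves, $\HH^*_{\et}(Y,\mathcal K)=\HH^*_{\et}(X,\mathcal K|_X)$ \cite{Gabber}.
\end{enumerate}

Azumaya algebras also lift from $X$ to $Y$. Indeed, the underlying vector bundle lifts by (H2), and (H3) applies to the scheme of Azumaya algebra structures on this bundle, which is a form of $\GL_{e^2}/\mathrm{PGL}_e$.

\subsection{Twisted coefficients}\label{sec:twists}

Our reference for this section is \cite{Morel}. Strictly $\A^1$-invariant sheaves form an abelian category, on which the contraction $\bM\mapsto\bM_{-1}$ is exact. A section of $\bM_{-1}$ is a section $f(t)$ of $\bM$ depending on $t\in\Gm$, with $f(1)=0$. A unit $a$ acts on $\bM_{-1}$ by
\[
(\langle a\rangle f)(t)=f(at)-f(a).
\]
The $j$ actions so obtained on $\bM_{-j}$ coincide \cite[Lemma 3.49]{Morel}. On a smooth scheme $Y$, both the Zariski and the Nisnevich cohomology of $\bM$ are computed by the flasque Rost-Schmid resolution \cite[Chapter 5]{Morel}, whose term of degree $j$ is $\bigoplus_{y\in Y^{(j)}}\bM_{-j}(k(y),\omega_{y/Y})$.

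Suppose that $\Gm^r$ acts on $\bM$ by group automorphisms. A $\Gm^r$-torsor $L$ on $Y$ then defines a twisted sheaf $\bM(L)$, Zariski locally isomorphic to $\bM$, and its cohomology is computed by the corresponding twist of the resolution. If $T\subset Y$ is a smooth closed subscheme of codimension $c$ with trivial normal bundle, homotopy purity gives
\begin{equation}\label{eqn:purity}
\HH^i_T(Y,\bM(L))\simeq \HH^{i-c}(T,\bM_{-c}(L)).
\end{equation}

A \emph{homotopy module} is a sequence $\bN=(\bN_j)_{j\in\Z}$ of strictly $\A^1$-invariant sheaves with isomorphisms $(\bN_j)_{-1}\simeq\bN_{j-1}$. Evaluation on fields identifies homotopy modules with Milnor-Witt cycle modules \cite{Feld}. In particular, graded subgroups of the $\bN(F)$ which are stable under restrictions, transfers, residues and the action of $\KMW_*$ define a homotopy submodule. We call $\bN$ \emph{oriented} if $\eta$ acts by zero. In that case $\langle a\rangle$ acts trivially, $\bN$ is a cycle module in the sense of Rost, and $\HH^i(-,\bN_0)$ is a homotopy invariant presheaf with transfers (\cite{Deglise}, \cite[Lecture 13]{MVW}).

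We need the following form of a theorem of Bachmann.

\begin{thm}[\cite{Bachmann,BY}]\label{thm:Bachmann}
For every strictly $\A^1$-invariant sheaf $\bM$, there are a homotopy module $\bN$ and a morphism $\bN_0\to\bM$ inducing an isomorphism $\bN_{-3}\simeq\bM_{-3}$.
\end{thm}

To be precise, it is proved in \cite[\S 4]{Bachmann} that over a perfect field $\Gm$-stabilization identifies the hearts of the categories of $3$-effective $S^1$-spectra and of $3$-effective $\mathbb P^1$-spectra. The effective cover $f_3\bM$ lies in the first heart \cite[\S 6]{BY}, and one takes $\bN_0=\pi_0(f_3\bM)$.

The next lemma removes the twists. Its last step uses the filtration studied by Levine in \cite{Levine}.

\begin{lem}\label{lem:devissage}
Let $T$ be a model, let $\bM(L)$ be a twisted sheaf on $T$ as above, and let $i\geq 3$. Suppose that $\HH^i(T,\bN_0)=0$ for every oriented homotopy module $\bN$ such that $\bN_{-3}$ is a subquotient of $\bM_{-3}$. Then $\HH^i(T,\bM(L))=0$.
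\end{lem}

\begin{proof}
Fix a factor of $\Gm^r$ and define $\theta:\bM\to\bM_{-1}$ by $\theta(x)(t)=t\cdot x-x$. This factor acts trivially on $\ker\theta$. Since $\theta(a\cdot x)=\langle a\rangle\theta(x)$, it acts through $\langle a\rangle$ on all contractions of $\bM/\ker\theta$. Both properties pass to equivariant subquotients, and $\theta$ commutes with the other factors. Treating the factors in turn, we are reduced to the case where $t\in\Gm^r$ acts on $\bM_{-j}$, for all $j\geq1$, by $\langle\chi(t)\rangle$ for a character $\chi$.

Take $\bN_0\to\bM$ as in Theorem \ref{thm:Bachmann}, and let $t$ act on $\bN$ by $\langle\chi(t)\rangle$. The induced map of Rost-Schmid resolutions is equivariant in degrees $\geq 1$, so it can be twisted by $L$ in these degrees, and it is bijective in degrees $\geq 3$. Thus $\HH^i(T,\bM(L))$ is a quotient of $\HH^i(T,\bN_0(L))$.

For $m\geq 0$, let $\bN^{(m)}(F)\subset\bN(F)$ be generated by the transfers, from finite extensions $E/F$, of the products $ax$ with $a\in\KMW_*(E)$ and $x\in\bN_j(E)$, $j\leq -m$. By the projection and base change formulas, these groups are stable under products, transfers and restrictions. To see that they are stable under residues, which commute with transfers, take a valuation of $E$ with uniformizer $\varpi$. Write $a=a'+a''[\varpi]$, where $a'$ and $a''$ only involve $\eta$ and symbols of units. Then $\partial(ax)$ is a $\KMW_*$-linear combination of $\partial x\in\bN_{j-1}$ and $\partial([\varpi]x)\in\bN_j$, as required.

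We obtain a decreasing sequence of homotopy submodules with $\bN^{(0)}_0=\bN_0$ and $\eta\bN^{(m)}\subset\bN^{(m+1)}$. Its successive quotients are oriented. Let $w$ be the dimension of the smooth scheme defining $T$. A field $E$ of transcendence degree $w$ over $k$ satisfies $\mathrm I^{w+1}(E)=0$, so that $\eta\KMW_s(E)=0$ for $s>w$. Therefore $\eta\bN^{(w)}_1$ vanishes at the generic points of $T$, hence on $T$. This means that $\bN_0^{(w)}$ agrees on $T$ with the degree $0$ part of the oriented module $\bN^{(w)}/\eta$. So $\bN_0(L)$ has a finite filtration whose quotients are sheaves to which the hypothesis applies.
\end{proof}

\subsection{Stiefel varieties and Suslin matrices}\label{sec:Stiefel}

Let $V_{n,m}$ be the variety of injective linear maps $(b,a):k^m\to k^n\oplus k^m$, pointed by $(0,1)$. From now on $n,m\geq 2$. The action on the base point gives a morphism $\GL_{n+m}\to V_{n,m}$ and an $\A^1$-fiber sequence (\cite[Chapter 8]{Morel}, \cite{AHW})
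\[
\GL_n\to\GL_{n+m}\to V_{n,m}.
\]
The group $\GL_n\times\GL_m$ acts by conjugation on the last two terms and preserves their base points. Elementary matrices act trivially on the homotopy sheaves, by $\A^1$-invariance. So the action on these sheaves factors through $\Gm^2$ via the two determinants. We let $\mathbf A_i$ and $\mathbf C_i$ be the kernel and the cokernel of $\pia_i(\GL_{n+m})\to\pia_i(V_{n,m})$.

\begin{lem}\label{lem:Stiefel}
The space $V_{n,m}$ is $\A^1$-$(n-1)$-connected. The sheaf $\mathbf C_n$ is a quotient of $\KMW_{n+1}/n!$, with $(s,t)\in\Gm^2$ acting by $\langle s\rangle$. The sheaves $(\mathbf A_n)_{-n-1}$ and $\mathbf C_{n+1}$ are torsion.
\end{lem}

\begin{proof}
By \cite{Morel}, $\A^q\setminus0$ is $\A^1$-$(q-2)$-connected, with $\pia_{q-1}=\KMW_q$. The fiber sequences $\GL_{q-1}\to\GL_q\to\A^q\setminus 0$ then give the connectivity statement. They also show that the inclusion $\A^{n+1}\setminus0=V_{n,1}\to V_{n,m}$, $v\mapsto v\oplus 1$, is onto on $\pia_n$. If we represent $(s,t)$ by $\mathrm{diag}(s,1,\ldots,1,t)$, it acts on $V_{n,1}$ by multiplying one coordinate by $s$, hence on $\KMW_{n+1}$ by $\langle s\rangle$.

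Suslin's matrices \cite{SusFree} complete the universal unimodular vector $(x_1^{(q-1)!},x_2,\ldots,x_q)$. Thus a self-map of $\A^q\setminus 0$ of degree $(q-1)!\in\mathrm{GW}(k)=\Z$ factors up to homotopy through $\GL_q$. For $q=n+1$ this proves the assertion on $\mathbf C_n$.

For $q\geq2$, the fundamental class $\A^q\setminus0\to\mathrm K(\Z(q),2q-1)$ is a rational equivalence, because $k$ is not formally real \cite[\S5]{AFH}. This has two consequences for $i\geq 2$. First, $\pia_i(\A^q\setminus0)_{-q-1}$ is torsion. So $\pia_n(\GL_n)_{-n-1}$ is torsion, and so is its quotient $(\mathbf A_n)_{-n-1}$. Second, the above self-map is a rational equivalence, so $\pia_i(\GL_q)\to\pia_i(\A^q\setminus0)$ is rationally onto. Each map $\pia_n(\GL_{q-1})\to\pia_n(\GL_q)$ therefore has torsion kernel. Hence $\mathbf C_{n+1}=\ker(\pia_n(\GL_n)\to\pia_n(\GL_{n+m}))$ is torsion.
\end{proof}

For $r=1,2$, let $\Omega_r\subset V_{n,m}$ be the reduced closed subvariety of those $(b,a)$ for which $\ker b$ contains an $a$-stable subspace of dimension $r$. It is stable under $\GL_n\times\GL_m$, and $\Omega_2\subset\Omega_1$. These are the unobservability loci of linear control theory. They play here the role of Miller's filtration of Stiefel manifolds \cite{Miller}.

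\begin{lem}\label{lem:pencil}
The subvariety $\Omega_r$ has codimension at least $rn$, and $\Omega_1\setminus\Omega_2$ is smooth of codimension $n$. The formula $(b,a,t)\mapsto(tb,ta+1-t)$ defines a morphism $(V_{n,m}\setminus\Omega_1)\times\A^1\to V_{n,m}$.
\end{lem}

\begin{proof}
For a fixed $r$-dimensional subspace $U\subset k^m$, the conditions $bU=0$ and $aU\subset U$ are $rn+r(m-r)$ independent linear conditions. So the variety $\widetilde\Omega_r$ of triples $(b,a,U)$ is smooth of dimension $\dim V_{n,m}-rn$. It is proper over $V_{n,m}$, with image $\Omega_r$.

Two distinct stable lines in $\ker b$ span a stable plane. Likewise, if $x+\epsilon y$ spans a first order deformation of such a line, with $(b,a)$ fixed, then $x$ and $y$ span a stable subspace of $\ker b$. Outside $\Omega_2$ the map $\widetilde\Omega_1\to V_{n,m}$ is thus injective and unramified, hence a closed immersion.

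Finally, a nonzero vector killed by $(tb,ta+1-t)$ can only exist if $t\neq0$. It is then an eigenvector of $a$ lying in $\ker b$.
\end{proof}

\subsection{Representability}

Let $\Lambda$ be an Azumaya algebra over a local ring. If $P_1$ and $P_2$ are projective and the reduced rank of $P_1$ is at most that of $P_2$, there is a surjection $P_2\to P_1$ modulo the maximal ideal, and it lifts. Consequently projective modules are determined by their reduced rank, and by Euclid's algorithm they are all multiples of a single one.

\begin{thm}\label{thm:rep}
Let $\Lambda$ be an Azumaya algebra on a smooth connected affine $k$-scheme $W$. Let $P$ be a projective module of reduced rank at least $2\ind(\Lambda)$, and let $H$ be the $W$-group scheme $\Aut_\Lambda(P)$. For every smooth affine $W$-scheme $U$, the natural map
\[
\HH^1(U,H)\to[U,\mathrm BH]_{\A^1}
\]
is bijective, where the target is computed in the motivic homotopy category over $W$.
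\end{thm}

\begin{proof}
By \cite[Theorem 2.3.5]{AHW}, it suffices that $\HH^1(-,H)$ be $\A^1$-invariant on smooth affine $W$-schemes. Over a regular ring containing a field, Nisnevich torsors under a totally isotropic reductive group are $\A^1$-invariant (\cite{Stavrova}, \cite{Cesnavicius}). For the inner form $H$ of $\GL_n$, total isotropy means that $H$ has a proper parabolic subgroup over each local ring of $W$. By the preceding discussion $P$ is locally a sum of two nonzero modules, and the stabilizer of one of them is such a subgroup.
\end{proof}

\section{Cancellation with supports}\label{sec:cancellation}

Let $X$, $\Lambda$ and $n$ be as in Theorem \ref{thm:main}, so that $n\geq2$ and $\dim X\leq n+1$. Let $P$ and $P'$ be projective of reduced rank $n$, with $P'\oplus Q\simeq P\oplus Q$ for a projective module $Q$. We may assume that $Q$ has reduced rank $m\geq2$. The isomorphism provides a split injection $v:Q\to P\oplus Q$ with cokernel $P'$.

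Let $V(P,Q)$ be the open subscheme of split injections in the vector bundle $\Hom_\Lambda(Q,P\oplus Q)$, pointed by $(0,1)$. It is an \'etale form of $V_{n,m}$, whose transition maps are given by conjugation. By descent it contains closed subschemes $\Omega_1\supset\Omega_2$, to which Lemma \ref{lem:pencil} applies relatively to the base.

\subsection{Reduction to a curve}

\begin{lem}\label{lem:position}
After composing $v$ with an automorphism of $P\oplus Q$, we may assume that $\dim v^{-1}(\Omega_1)\leq1$ and $v^{-1}(\Omega_2)=\emptyset$.
\end{lem}

\begin{proof}
Choose finite dimensional $k$-subspaces generating the $A$-modules $\Hom_\Lambda(P,Q)$ and $\Hom_\Lambda(Q,P)$. At each closed point $x\in X$, the corresponding elementary automorphisms of $P\oplus Q$ fill out two opposite unipotent radicals in $\SL_{n+m}$. These generate $\SL_{n+m}$. An alternating product of fixed length therefore gives a family of automorphisms, parametrized by an affine space $\A^N$, such that $\gamma_x:\A^N\to\SL_{n+m}$ is surjective for every $x$.

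Let $g(c)$, for $c\in(\A^N)^{2n}$, be the product of $2n$ independent members of this family. Taking products improves flatness, as in \cite{GlH}. Indeed, fix $x$ and a dense open subset of $\A^N$ on which $\gamma_x$ is flat. Then $c\mapsto g(c)_x$ is flat wherever at least one component of $c$ lies in this subset, hence outside a closed subset of codimension $\geq 2n$. The orbit maps $\SL_{n+m}\to V_{n,m}$ are flat as well. For $r=1,2$, the set of $c$ with $g(c)v(x)\in\Omega_r$ thus has codimension at least $rn$.

It follows that the closed set of pairs $(c,x)$ with $g(c)v(x)\in\Omega_r$ has dimension at most $2nN+n+1-rn$. Its fiber over a general $c$ has dimension at most $n+1-rn$. This number is $1$ for $r=1$ and is negative for $r=2$.
\end{proof}

We now pass to a smooth scheme. By Section \ref{sec:models}, we can embed $X$ in a smooth connected affine scheme $W_0$ to which $\Lambda$, $P$ and $Q$ extend. We also extend finitely many modules whose reduced ranks have greatest common divisor $\ind(\Lambda)$, so that the index is unchanged. The section $v$ embeds $X$ as a closed subscheme of the vector bundle $\Hom_\Lambda(Q,P\oplus Q)$ over $W_0$, and its image lies in the open subset $V(P,Q)\setminus\Omega_2$. Choose a principal open subset $W$ of this vector bundle with
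\[
X\subset W\subset V(P,Q)\setminus\Omega_2 .
\]
We pull $\Lambda$, $P$, $Q$ and $V(P,Q)$ back to $W$. The tautological injection over $W$ extends $v$, and we still call it $v$. By Lemmas \ref{lem:pencil} and \ref{lem:position}, the closed subscheme $Z=W\cap\Omega_1$ has the following properties:
\begin{enumerate}
\item[(a)] $Z$ is smooth of codimension $n$, and $C=Z\cap X$ has dimension at most $1$;
\item[(b)] over $W\setminus Z$, the section $v$ is $\A^1$-homotopic to the base section of $V(P,Q)$.
\end{enumerate}
Both properties persist if we replace $W$ by a connected neighborhood of $X$, or by $W\times\A^N$ with $X\subset W\times 0$, and $Z$ by its preimage.

\subsection{A split threefold}

\begin{prop}\label{prop:threefold}
After such replacements, the model $Y$ of $X$ defined by $W$ has a closed subscheme $T$, of codimension $n-2$ and with trivial normal bundle, such that:
\begin{enumerate}
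\item $T$ contains the preimage of $Z$;
\item $T$ is a model of $\Sigma=T\cap X$, and $\dim\Sigma\leq3$;
\item $\Lambda$ splits on the henselization $Y'$ of $Y$ along $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J$ be the ideal of $Z$. By Serre's splitting theorem, the restriction of $J/J^2$ to $C$ has a free summand of rank $n-2$. Choose $f_1,\ldots,f_{n-2}\in J$ whose differentials are independent at every point of $C$. We will only modify them modulo $J^2$. By the Chinese remainder theorem, such a modification can make $f_i$ equal to $1$ on any given closed subset of $X$ disjoint from $C$. Proceeding in order, we require $f_i$ to be $1$ at some closed point outside $C$ of each irreducible component of $X\cap\{f_1=\cdots=f_{i-1}=0\}$ not contained in $C$. Then $\Sigma=X\cap\{f_1=\cdots=f_{n-2}=0\}$ has dimension at most $3$.

We claim that this can be done so that $\Lambda$ splits on $\Sigma_{\mathrm{red}}$. If $n\leq3$, then $\ind(\Lambda)=1$. The Brauer class is killed by every reduced rank, so it is trivial and there is nothing to do. Suppose that $n\geq4$. The Brauer group of $C$ vanishes \cite[\S1]{Grothendieck}, so $\Lambda|_C$ is the endomorphism algebra of a vector bundle, and this bundle has a summand of rank one. Thus $\Lambda|_C$ contains an idempotent of rank one. By (H2), after passing to a neighborhood, it lifts to a rank one idempotent $\varepsilon\in\Lambda/J^2\Lambda$. Choose $\varphi\in\Lambda$ with
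\[
\varphi\equiv 1-\varepsilon+f_1\varepsilon \pmod{J^2}
\]
and with $\varphi=1$ at the finitely many points where $f_1$ is required to be $1$. Then $\Nrd(\varphi)\equiv f_1$ modulo $J^2$, and we replace $f_1$ by $\Nrd(\varphi)$. The closed subset of $X$ where $\varphi$ has corank at least $2$ is disjoint from $C$. When choosing $f_2$, we require in addition that $f_2=1$ on this subset. Then $\varphi$ has corank exactly $1$ at every point of $\Sigma$. So $\Lambda/\varphi\Lambda$ restricts on $\Sigma_{\mathrm{red}}$ to a projective module of reduced rank $1$, which proves the claim.

It remains to achieve smoothness. Let $h_1,\ldots,h_s$ generate $J^2$. Replace $W$ by $W\times\A^{(n-2)s}$, with coordinates $y_{ij}$, and $f_i$ by $f_i+\sum_jy_{ij}h_j$. The new functions vanish on $Z$ and have the same restrictions to $X$ as the old ones. Their differentials are independent at the points of $C$ by construction, and at the other points of $\Sigma$ because some $h_j$ is nonzero there. So their zero scheme is smooth of codimension $n-2$ near $\Sigma$, and its preimage $T\subset Y$ satisfies (1) and (2). The pairs $(Y',T)$ and $(T,\Sigma_{\mathrm{red}})$ are henselian, hence so is $(Y',\Sigma_{\mathrm{red}})$. By (H2), a projective module of reduced rank $1$ lifts from $\Sigma_{\mathrm{red}}$ to $Y'$, which gives (3).
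\end{proof}

\subsection{The obstruction argument}

Let $\mathcal G$ and $\mathcal F$ be the motivic localizations over $W$ of the pointed smooth $W$-schemes $\Aut_\Lambda(P\oplus Q)$ and $V(P,Q)$. The action on the base section gives a map $\mathcal G\to\mathcal F$. For a sheaf of pointed spaces $\mathcal E$, we write $\mathcal E_T(Y)$ for the homotopy fiber of $\mathcal E(Y)\to\mathcal E(Y\setminus T)$ over the base point. The next statement is the only place where Theorem \ref{thm:vanishing} is used.

\begin{prop}\label{prop:lift}
The map $\pi_0\mathcal G_T(Y)\to\pi_0\mathcal F_T(Y)$ is surjective.
\end{prop}

\begin{proof}
By Nisnevich excision we may replace $Y$ by $Y'$. There, Morita equivalence turns $P$ and $Q$ into vector bundles of ranks $n$ and $m$. Let $L$ be the $\Gm^2$-torsor given by their determinants. On the small Nisnevich site of $Y'$, the homotopy sheaves of $\mathcal G$ and $\mathcal F$ in degree $i\geq 2$ are $\pia_i(\GL_{n+m})(L)$ and $\pia_i(V_{n,m})(L)$, and $\mathcal F$ is $(n-1)$-connected.

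Let $\mathcal G'$ be the $(n-1)$-connected cover of $\mathcal G$, and let $\mathcal E$ be either $\mathcal G'$ or $\mathcal F$. As $\mathcal E$ is pointed and simply connected, its Postnikov tower consists of principal fibrations. The tower converges because $Y'$ is Noetherian of finite dimension. By \eqref{eqn:purity} and Theorem \ref{thm:vanishing}(1), we have $\HH^i_T(Y',\pi_j\mathcal E)=0$ for all $i\geq n+2$ and all $j$. Hence the stages beyond $n+1$ do not affect $\pi_0\mathcal E_T(Y')$, the map
\[
\pi_0\mathcal E_T(Y')\to\HH^n_T(Y',\pi_n\mathcal E)
\]
is onto, and its fibers are the orbits of an action of $\HH^{n+1}_T(Y',\pi_{n+1}\mathcal E)$. This description is natural for $\mathcal G'\to\mathcal F$. It is therefore enough to show that
\[
\HH^i_T(Y',\pi_i\mathcal G)\to\HH^i_T(Y',\pi_i\mathcal F)
\]
is onto for $i=n$ and $i=n+1$. This holds if $\HH^i_T(Y',\mathbf C_i(L))$ and $\HH^{i+1}_T(Y',\mathbf A_i(L))$ vanish. By \eqref{eqn:purity}, the four groups in question are
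\begin{gather*}
\HH^2(T,(\mathbf C_n)_{2-n}(L)),\qquad \HH^3(T,(\mathbf A_n)_{2-n}(L)),\\
\HH^3(T,(\mathbf C_{n+1})_{2-n}(L)),\qquad \HH^4(T,(\mathbf A_{n+1})_{2-n}(L)).
\end{gather*}
In view of Lemma \ref{lem:Stiefel}, they vanish by parts (3), (2), (2) and (1) of Theorem \ref{thm:vanishing}, respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The cokernel of the universal injection on $V(P,Q)$ has reduced rank $n$, so it is Zariski locally isomorphic to $P$. It defines a map $V(P,Q)\to\mathrm BH$ in the motivic homotopy category over $W$, where $H=\Aut_\Lambda(P)$. This cokernel becomes isomorphic to $P$ on $\Aut_\Lambda(P\oplus Q)$. So the composite $\mathcal G\to\mathcal F\to\mathrm BH$ is homotopic to the constant map.

By property (b) and Proposition \ref{prop:threefold}(1), the class of $v$ in $\pi_0\mathcal F(Y)$ comes from $\pi_0\mathcal F_T(Y)$. By Proposition \ref{prop:lift} it comes from $\pi_0\mathcal G(Y)$. Its image in $[U,\mathrm BH]_{\A^1}$ is therefore trivial for some neighborhood $U$ of $X$. By Theorem \ref{thm:rep}, the cokernel of $v$ is isomorphic to $P$ on $U$. Restricting to $X$, we get $P'\simeq P$.
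\end{proof}

\subsection{Two counterexamples}

The first example is of the type constructed in \cite{OS} and by Stafford in \cite{Stafford}. We include the short proof.

\begin{prop}\label{prop:torus}
Let $e\geq2$ be invertible in $k$. There is an Azumaya algebra $\Lambda$ of degree and index $e$ on $\Gm^2$ for which $s_e$ is not injective.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive $e$-th root of unity and let $\Lambda=k\langle x^{\pm1},y^{\pm1}\rangle/(xy-\zeta yx)$. This is an Azumaya algebra of degree $e$ over $k[x^{\pm e},y^{\pm e}]$. It is a domain, so its index is $e$. The module $N=\Lambda/(1-y)\Lambda$ has basis $(x^i)_{i\in\Z}$, and $y$ acts on $x^i$ by $\zeta^i$. Hence $1+x$ generates $N$. By Schanuel's lemma, its annihilator $I$ satisfies $I\oplus\Lambda\simeq\Lambda^2$.

Suppose that $I=c\Lambda$. The ideal $I$ contains $(y-1)(y-\zeta)$, so $c$ is homogeneous in $x$, and we may assume that $c\in k[y^{\pm1}]$. Then $c(1)=c(\zeta)=0$. It follows that $\Lambda/c\Lambda$ has rank at least $2$ over $k[x^{\pm1}]$, whereas $N$ has rank $1$. So $I$ is not free.
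\end{proof}

Adjoining central variables gives such examples in every dimension $d\geq2$. The second example shows that the Azumaya hypothesis cannot be dropped.

\begin{prop}\label{prop:order}
Let $d\geq3$, let $B=\C[t_0,\ldots,t_d]/(\sum t_i-1)$ and let $s=t_0\cdots t_d$. The order $\Lambda=B+s\mathrm M_2(B)$ has a stably free module of rank $d-1$ which is not free.
\end{prop}

\begin{proof}
Put $n=d-1$ and $\overline B=B/s$. An element of $\GL_r(\overline B)$ is a map from the simplicial sphere $\partial\Delta^{n+1}$ to the simplicial group $\GL_r(\C[\Delta^\bullet])$, whose homotopy groups are the $\pia_i(\GL_r)(\C)$ \cite{AHW}. Taking homotopy classes and then the Chern class $c_{n+1}$, we get a homomorphism
\[
c:\mathrm K_1(\overline B)\to\pia_n(\GL)(\C)=\mathrm K_{n+1}(\C)\to\mathrm K^{\mathrm M}_{n+1}(\C).
\]
It kills $\mathrm K_1(B)$. It also kills $\GL_n(\overline B)$, since $c_{n+1}$ is trivial on $\mathrm{BGL}_n$. On the other hand, $\GL_{n+1}(\overline B)$ surjects onto $\pia_n(\GL)(\C)$, the class $c_{n+1}$ is multiplication by $\pm n!$ on symbols, and $\mathrm K^{\mathrm M}_{n+1}(\C)$ is not torsion. So there is $h\in\GL_{n+1}(\overline B)$ with $2c(h)\neq0$.

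We have a Milnor square $\Lambda=\mathrm M_2(B)\times_{\mathrm M_2(\overline B)}\overline B$. Let $P$ be obtained by patching free modules of rank $n$ along
\[
g=h^2\oplus1\in\GL_{2n}(\overline B)=\GL_n(\mathrm M_2(\overline B)).
\]
The map $\mathrm K_1(\overline B)\to\mathrm K_1(\mathrm M_2(\overline B))=\mathrm K_1(\overline B)$ is multiplication by $2$, so its image contains $[g]$. By the Mayer-Vietoris sequence, $P$ is stably free. If $P$ were free, $g$ would be a product of matrices coming from $\GL_{2n}(B)$ and from $\GL_n(\overline B)$. This would give $2c(h)=c(g)=0$.
\end{proof}

\section{Vanishing on models of threefolds}\label{sec:vanishing}

We now prove Theorem \ref{thm:vanishing}. In this section $X$ is a reduced affine scheme of dimension at most $3$, and $T$ is the model defined by an embedding $X\subset W$. Thanks to Lemma \ref{lem:devissage}, most of the work concerns oriented homotopy modules.

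\subsection{Moving by finite correspondences}

Choose a vector bundle on $W$ whose sum with the tangent bundle is free. Its total space has a free cotangent bundle, and $T$ is a retract of the model that it defines. To prove that a cohomology class of an oriented homotopy module vanishes on $T$, we may thus assume that $W$ has a free cotangent bundle and, after passing to a neighborhood, that the class is defined on $W$. The following variant of Chow's moving lemma relies on perturbations of high degree, as in \cite{SusChow}.

\begin{lem}\label{lem:moving}
Suppose that $W$ has a free cotangent bundle, and let $\mathcal S$ be a finite set of smooth irreducible locally closed subvarieties of $W$. There are smooth closed subschemes $\Gamma_0,\Gamma_1\subset W\times W$ with the following properties.
\begin{enumerate}
\item Both projections $q_1,q_2:\Gamma_\nu\to W$ are finite and flat.
\item The finite correspondence $[\Gamma_1]-[\Gamma_0]$ is $\A^1$-homotopic to the identity of $W$.
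\item If $S\in\mathcal S$ has codimension $c$, then the subscheme $q_1^{-1}(X)\cap q_2^{-1}(S)$ of $\Gamma_\nu$ has dimension at most $3-c$, and it is reduced if $c=3$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w=\dim W$ and let $u:W\to\A^w$ be a finite morphism. Let $J$ be the ideal of the diagonal $\Delta\subset W\times W$, and let $g_1,\ldots,g_w\in J$ lift a basis of $J/J^2$. Let $E'$ be the $k$-span of $1$ and of finitely many algebra generators of $\OO(W\times W)$. Let $E$ be the span of the products of $E'$ with finitely many generators of $J^2$. Then $E'$ surjects onto $\OO_z/\mathfrak m_z^2$ for every closed point $z$, and so does $E$ for $z\notin\Delta$. For $b_i\in E$, $b_i'\in E'$ and $N\geq2$, let $\Gamma\subset W\times W\times\A^1$ be defined by
\[
\bigl(u_i(x)-u_i(y)\bigr)^N+g_i(x,y)+b_i(x,y)+\lambda b'_i(x,y)=0,\qquad 1\leq i\leq w.
\]

We claim that for $N$ large, independently of $b$ and $b'$, the projections $(x,\lambda)$ and $(y,\lambda)$ from $\Gamma$ to $W\times\A^1$ are finite. By symmetry we treat the first. It is affine, so it suffices to check the valuative criterion of properness. Consider a point of $\Gamma$ over a valued field such that $x$ and $\lambda$ are integral, and put $\delta=\max_i|u_i(x)-u_i(y)|$. Suppose that $\delta>1$. Functions on $W\times W$ are integral over the subring generated by the functions of $x$ and the $u_i(y)$. So there is a constant $\kappa$, depending only on the finite dimensional space spanned by $E$, $E'$ and the $g_i$, such that all elements of this space have absolute value at most $\delta^\kappa$. For $N>\kappa$ this contradicts the equation whose index realizes $\delta$. Hence $u(y)$ is integral, and so is $y$. This proves the claim. Since $\Gamma$ is cut out by $w$ equations, it is then Cohen-Macaulay of pure dimension $w+1$, and the two projections are flat.

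For $\lambda=0$ the equations generate $J/J^2$, so the fiber of $\Gamma$ is a disjoint union $\Delta\sqcup\Gamma_0$. Let $\Gamma_1$ be the fiber at $\lambda=1$. This gives (1) and (2). By Bertini's theorem for families which generate first order jets, valid in any characteristic, a general choice of $b$ and then of $b'$ makes $\Gamma_0$ and $\Gamma_1$ smooth and transverse to any given finite collection of smooth subvarieties of $W\times W$. Stratify $X$ by smooth subvarieties $X_j$, those of dimension $3$ being open in $X$. Transversality to the $X_j\times S$ gives (3).
\end{proof}

Here is how the lemma will be used. For $\nu=0,1$, put
\[
T'=\Gamma_\nu\times_{q_1,W}T,\qquad X'=q_1^{-1}(X),
\]
and let $q:T'\to W$ be the flat morphism induced by $q_2$. Then $T'$ is a model of $X'$, and $\dim X'\leq3$. Let $\bN$ be oriented and let $\alpha\in\HH^i(W,\bN_0)$. By (2), $\alpha$ is the difference of the transfers along $q_1$ of the two classes $q_2^*\alpha$. Therefore \emph{$\alpha$ vanishes on $T$ as soon as $q^*\alpha=0$ on $T'$ for $\nu=0$ and $\nu=1$}. We keep this notation below, and we choose $\mathcal S$ according to $\alpha$.

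\begin{cor}\label{cor:cd}
If $\bN$ is oriented, then $\HH^i(T,\bN_0)=0$ for $i\geq4$.
\end{cor}

\begin{proof}
A class $\alpha\in\HH^i(W,\bN_0)$ is supported on a closed subset $Z$ of codimension $i$. Let $\mathcal S$ be a stratification of $Z$. Then $q^{-1}(Z)$ misses $X'$, so it is empty by (H1).
\end{proof}

\subsection{Milnor $K$-theory with finite coefficients}

\begin{prop}\label{prop:Milnor}
For every prime $\ell$, we have $\HH^2(T,\KM_j/\ell)=0$ for all $j\geq3$, and $\mathrm{CH}^3(T)/\ell=\HH^3(T,\KM_3/\ell)=0$.
\end{prop}

\begin{proof}[Proof for $\ell\neq\mathrm{char}(k)$]
By the norm residue theorem \cite{Voevodsky}, $\KM_j/\ell$ is the sheaf $\mathcal H^j$ associated with $\HH^j_{\et}(-,\Z/\ell)$. We first show that
\begin{equation}\label{eqn:highweight}
\HH^i(T,\mathcal H^j)=0\qquad\text{for all $i$ and all $j\geq4$.}
\end{equation}
By Corollary \ref{cor:cd} we may assume that $i\leq3$. Represent $\alpha\in\HH^i(W,\mathcal H^j)$ by a cocycle supported on a reduced closed subscheme $Z$ of pure codimension $i$. Its components come from a class $a\in\HH^{j-i}_{\et}(U,\Z/\ell)$ on a dense affine open subset $U\subset Z$. The inclusion $\iota:U\to W$ is affine. By Artin's theorem \cite[XIV, 3.1]{SGA4}, the constructible sheaf $R^b\iota_*\Z/\ell$ is thus supported in codimension at least $i+b$. Let $\mathcal S$ stratify these supports. Then the restriction of $q^*R^b\iota_*\Z/\ell$ to the affine scheme $X'$ is supported in dimension at most $3-i-b$, so it has no cohomology above that degree \cite[XIV, 3.2]{SGA4}. Since $j-i>3-i$, property (H4) gives
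\[
\HH^{j-i}_{\et}(T',q^*R\iota_*\Z/\ell)=\HH^{j-i}_{\et}(X',q^*R\iota_*\Z/\ell)=0.
\]
The pull-back of $a\in\HH^{j-i}_{\et}(W,R\iota_*\Z/\ell)$ to $q^{-1}(U)$ factors through this group, so it is zero. As $q$ is flat, the components of the cocycle $q^*\alpha$ are multiples of the restrictions of $a$ to the generic points of $q^{-1}(U)$. Hence $q^*\alpha=0$, which proves \eqref{eqn:highweight}.

The Bloch-Ogus spectral sequence $E_2^{i,j}=\HH^i(T,\mathcal H^j)\Rightarrow\HH^{i+j}_{\et}(T,\Z/\ell)$ of \cite{BO} is therefore concentrated in the range $i,j\leq3$. No nonzero differential enters or leaves $E^{2,3}$ or $E^{3,3}$. These two groups are thus subquotients of $\HH^5_{\et}(T,\Z/\ell)$ and $\HH^6_{\et}(T,\Z/\ell)$, which vanish by (H4) and Artin's theorem for $X$.
\end{proof}

\begin{proof}[Proof for $\ell=p=\mathrm{char}(k)$]
On smooth schemes, $\KM_j/p$ is the kernel of $1-C^{-1}:\Omega^j\to\Omega^j/d\Omega^{j-1}$, where $C$ is the Cartier operator (\cite{BK}, \cite{GL}). Let $\widetilde\nu(j)$ be the Nisnevich cokernel of this map. Its source and target are coherent via Frobenius, so they have no higher cohomology on $T$. The connecting maps
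\begin{equation}\label{eqn:connecting}
\HH^{i}(T,\widetilde\nu(j))\to\HH^{i+2}(T,\KM_j/p)
\end{equation}
are therefore surjective for $i=0$ and bijective for $i\geq1$. In particular $\HH^i(T,\widetilde\nu(j))=0$ for $i\geq2$, by Corollary \ref{cor:cd}.

We also recall the classical fact that $\widetilde\nu(j)(F)=0$ for $j\geq3$ if $F/k$ is finitely generated of transcendence degree at most $3$. The only case where $\Omega^j_F\neq0$ is $j=\mathrm{trdeg}(F)=3$, and there one needs $1-C$ to be onto on $\Omega^3(U)$ for a smooth affine threefold $U$. Filter this module by degree with respect to finite sets of algebra and module generators. The operator $C$ sends degree $s$ to degree at most $s/p+\mathrm{const}$. So $\Omega^3(U)$ is a union of finite dimensional $C$-stable subspaces, and on these $1-C$ is onto because $k$ is algebraically closed.

Let $\mathcal D$ be the cofiber of the cyclotomic trace $\mathrm K/p\to\mathrm{TC}/p$, formed with nonconnective $K$-theory. It is a Nisnevich sheaf of spectra, and it commutes with filtered colimits of rings \cite{CMM}. We use two further facts.
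\begin{enumerate}
\item[(i)] On smooth $k$-schemes, the homotopy sheaves of $\mathcal D$ are $\pi_i\mathcal D=\widetilde\nu(i+1)$ (\cite{GL}, \cite{GH}; see \cite[\S4]{CMM}).
\item[(ii)] The analogue of $\mathcal D$ formed with connective $K$-theory takes the same value on the two members of a henselian pair \cite[Theorem A]{CMM}.
\end{enumerate}
The cofiber of the map from this analogue to $\mathcal D$ is the suspension of $(\tau_{<0}\mathrm K)/p$, whose homotopy lies in degrees $\leq1$. So that map is bijective on $\pi_i$ for $i\geq2$ and injective on $\pi_1$, and it is an equivalence on regular rings.

By (ii), the map $\pi_i\mathcal D(T)\to\pi_i\mathcal D(X)$ is thus injective for $i\geq1$. Applying (ii) to the henselian local rings of $X$, we see that for $i\geq2$ the stalk of $\pi_i\mathcal D$ at $x\in X$ is $\widetilde\nu(i+1)(k(x))=0$. By Nisnevich descent on $X$, we get $\pi_i\mathcal D(X)=0$ for $i\geq2$, and every locally trivial element of $\pi_1\mathcal D(X)$ is zero. The same two statements follow for $T$. On the other hand, the descent spectral sequence of $T$ has only two columns, and it gives exact sequences
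\[
0\to\HH^1(T,\widetilde\nu(i+2))\to\pi_i\mathcal D(T)\to\HH^0(T,\widetilde\nu(i+1))\to0.
\]
Taking $i\geq2$, we find that $\HH^0(T,\widetilde\nu(j))=0$ for $j\geq3$. Taking $i=1$, we find that $\HH^1(T,\widetilde\nu(3))=0$. We conclude by \eqref{eqn:connecting}.
\end{proof}

\subsection{Torsion coefficients in degree three}

\begin{prop}\label{prop:top}
If $\bN$ is oriented and $\bN_{-3}(k)$ is torsion, then $\HH^3(T,\bN_0)=0$.
\end{prop}

\begin{proof}
Represent $\alpha\in\HH^3(W,\bN_0)$ by a cocycle supported on a reduced closed subscheme $Z$ of pure codimension $3$. Its components come from a section $a\in\bN_{-3}(U)$ on a smooth dense affine open subset $U\subset Z$. Let $\mathcal S$ consist of the components of $U$ and of a stratification of $Z\setminus U$. Then $q^{-1}(Z)\cap X'$ is finite and reduced, and it maps to $U$. By (H1) and (H2), $q^{-1}(Z)$ is a disjoint union of henselian local schemes $Z_x$, one for each point $x$ of this finite set, and $q(Z_x)\subset U$. We have
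\[
q^*\alpha=\sum_x[Z_x]\cdot q^*a,
\]
where $[Z_x]\cdot q^*a$ is the cocycle whose component at a generic point of $Z_x$ is the restriction of $a$ times the multiplicity of that point. Let $a_x\in\bN_{-3}(k)$ be the value of $a$ at $q(x)$. We claim that $[Z_x]\cdot q^*a$ is cohomologous to $[Z_x]\cdot a_x$.

Let $I$ be the ideal of $Z_x$ in $T'$. The module $I/I^2$ is free of rank $3$, because $U$ is smooth, $q$ is flat and $Z_x$ is local. Lift a basis to $g_1,g_2,g_3\in I$. Their zero scheme is a disjoint union $Z_x\sqcup D$. Modifying the $g_i$ modulo $I^2$ by prime avoidance, we may assume that $D$ is empty or of pure codimension $3$. Then $[Z_x]+[D]=0$ in $\mathrm{CH}^3(T')$.

The closed subschemes $Z_x$ and $X'\cup D$ meet exactly in the reduced point $x$. So there is a morphism from their union to $U$ which is $q$ on $Z_x$ and is constant, equal to $q(x)$, on $X'\cup D$. By (H1) and (H3) it extends to a morphism $\psi:T'\to U$. The global section $\psi^*a-a_x$ of $\bN_{-3}$ restricts to zero at the generic points of $D$. Multiplying it with the zero class $[Z_x]+[D]$, we obtain
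\[
0=([Z_x]+[D])\cdot(\psi^*a-a_x)=[Z_x]\cdot q^*a-[Z_x]\cdot a_x
\]
in $\HH^3(T',\bN_0)$, as claimed.

Thus $q^*\alpha$ lies in the image of $\mathrm{CH}^3(T')\otimes\bN_{-3}(k)$. The first factor is divisible, by Proposition \ref{prop:Milnor} applied to $T'$, and the second is torsion. So the tensor product is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Parts (1) and (2) follow from Lemma \ref{lem:devissage}, together with Corollary \ref{cor:cd} and Proposition \ref{prop:top} respectively.

For (3), consider the filtration $\KMW_3\supset\mathbf I^4\supset\mathbf I^5\supset\cdots$, which is finite on $T$. Its graded pieces are $\KM_3$ and the sheaves $\KM_j/2$ for $j\geq4$ (\cite{OVV}, and \cite{Kato} in characteristic $2$), and units act trivially on them. Taking images in $\bM$ and refining, we obtain a finite filtration of $\bM(L)$ whose graded pieces are untwisted quotients of sheaves $\KM_j/\ell$, with $j\geq3$ and $\ell$ prime. For such a quotient $\mathbf Q=(\KM_j/\ell)/\mathbf R$, we have an exact sequence
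\[
\HH^2(T,\KM_j/\ell)\to\HH^2(T,\mathbf Q)\to\HH^3(T,\mathbf R).
\]
The left-hand group vanishes by Proposition \ref{prop:Milnor}, and the right-hand one by part (2).
\end{proof}

\end{document}
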